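\documentclass{elsarticle}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{qu}{Question}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\End}{\operatorname{End}}

\title{The possible ranges of property $F\ell_p$ for $0<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
By results of Czuro\'n and of Lavy and Olivier, the exponents $p$ for which a group has the fixed point property $F\ell_p$ form an interval, possibly with the point $2$ removed.

We determine exactly which sets occur, both for countable groups and for finitely presented groups. For countable groups the only further restriction is the theorem of Fisher and Margulis at $p=2$. Subject to this, the right endpoint is arbitrary, and it may or may not belong to the interval. For finitely presented groups, the excluded endpoints are the suprema of computable sequences of rationals, and the included endpoints are the upper limits, other than $2$, of such sequences.
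\end{abstract}
\begin{keyword}
property $F\ell_p$, fixed point spectrum, property $(T)$, Steinberg group, finitely presented group.
\end{keyword}
\maketitle

\section{Introduction}

By the Delorme--Guichardet theorem, a countable group has Kazhdan's property $(T)$ exactly when all its affine isometric actions on Hilbert spaces have fixed points \cite{BHV}. Bader, Furman, Gelander and Monod \cite{BFGM} began the systematic study of the corresponding property $FB$ for other spaces $B$. We consider discrete groups and the real sequence spaces $\ell_p$, $0<p<\infty$. The \emph{fixed point spectrum} of $G$ is
$$\mathcal F(G)=\{p\in(0,\infty): G \text{ has property } F\ell_p\}.$$
An \emph{initial interval} is a set of the form $\emptyset$, $(0,p_c)$ with $0<p_c\le\infty$, or $(0,p_c]$ with $0<p_c<\infty$. We classify all spectra.

\begin{thm}\label{main}
For a set $F\subset(0,\infty)$ the following are equivalent.
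\begin{enumerate}
\item[(i)] $F=\mathcal F(G)$ for a countable group $G$.
\item[(ii)] $F=\mathcal F(G)$ for a finitely generated group $G$.
\item[(iii)] There is an initial interval $I$ such that either $F=I\setminus\{2\}$, or $F=I$ and $\sup I>2$.
\end{enumerate}
\end{thm}

Only countably many of these sets can come from finitely presented groups. Call $(0,p_c)$ \emph{effective} if $p_c=\sup_i q_i$ for a computable sequence of rationals $(q_i)$. Call $(0,p_c]$ \emph{effective} if $p_c=\limsup_i q_i$ for such a sequence. The empty interval also counts as effective.

\begin{thm}\label{mainfp}
A set $F$ is the spectrum of a finitely presented group if and only if it satisfies condition (iii) of Theorem \ref{main} with $I$ effective.
\end{thm}

For example, each of $(0,1)$, $(0,1]$, $(0,\sqrt2\,)$, $(0,2)$, $(0,\pi]$ and $(0,\pi]\setminus\{2\}$ is the spectrum of a finitely presented group. The construction also separates $\ell_p$ from general $L_p$ spaces within the class of Kazhdan groups.

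\begin{cor}\label{cor}
For every $q>2$ there is a finitely presented group which has $F\ell_p$ for all $p\in(0,\infty)$, but acts by affine isometries on an $L_q$ space without a fixed point.
\end{cor}

We now describe earlier work. Chatterji, Dru\c tu and Haglund \cite{CDH} asked whether property $FL_p$ always holds on an interval of exponents. Czuro\'n \cite{Cz} proved that $F\ell_q$ implies $F\ell_p$ for countable groups when $1<p<q$ and $p\ne2$. Independently, Lavy and Olivier \cite{LO} treated locally compact second countable groups and complex scalars. They showed that the part of the spectrum in $[1,\infty)$ is empty or equals $[1,p_c)$ or $[1,p_c]$, possibly with $2$ removed. They also gave examples where it is empty, an interval, or a union of two intervals. Marrakchi and de la Salle \cite{MS} answered the question of \cite{CDH} for general $L_p$ spaces and all $0<p<\infty$. In that setting the interval is known to be open, see \cite{MS,N}.

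As for particular groups, lattices in higher rank simple Lie groups have $F\ell_p$ for all $p>1$ \cite{BFGM}. Infinite hyperbolic groups fail it for large $p$ \cite{Yu}, and there are estimates of $p_c$ for random groups \cite{DM}. We know of no earlier group whose spectrum was shown to have a largest element, or to end at a point of $(1,2)$. The list of Lavy and Olivier thus suggests the following.

\begin{qu}
Which endpoints occur, and can the spectrum contain its right endpoint?
\end{qu}

Theorems \ref{main} and \ref{mainfp} give the full answer for countable and for finitely presented groups. In particular, every set in the list of \cite{LO} occurs, except $[1,2]$.

The implication (i)$\Rightarrow$(iii) is essentially known, and we include a short proof covering all $p>0$. What is new is the converse, and both directions of Theorem \ref{mainfp}. Our groups are modelled on a Steinberg group acting by permutations of coordinates, together with the translation by a vector having $\nu_j$ coordinates of size $2^{-j}$. We show that every non-trivial cocycle has to reproduce these multiplicities. For $p\neq2$, property $F\ell_p$ then holds exactly when $\sum_j\nu_j2^{-jp}=\infty$. Higman's embedding theorem is combined with elementary matrices over rings of endomorphisms in a similar way by Chatterji and Kassabov \cite{CK}. Descriptions of the values of other invariants in terms of computability appear in \cite{HM,He}.

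\section{Preliminaries}

All $G$-sets $Y$ are countable. We write $Y^L$ for the set of points fixed by a subgroup $L$, and $(gv)(y)=v(g^{-1}y)$ for a function $v$ on $Y$. Commutators are $[g,h]=ghg^{-1}h^{-1}$. For $p<1$ the metric on $\ell_p$ is $\|v-w\|_p^p$.

\subsection{Representations and cocycles}

A group has \emph{property $F\ell_p$} if each of its actions on $\ell_p$ by affine isometries has a fixed point. Such an action consists of a linear isometric representation and a cocycle, that is, a map $b$ with $b(gh)=b(g)+gb(h)$. It has a fixed point exactly when $b$ is a coboundary $\partial v(g)=gv-v$. As usual, $H^1$ denotes cocycles modulo coboundaries.

\begin{defi}
Let $J(G)$ be the set of $p\in(0,\infty)$ such that $H^1(G,\ell_p(Y))=0$ for every $G$-set $Y$.
\end{defi}

\begin{thm}[Banach--Lamperti \cite{La}]
For $0<p<\infty$, $p\ne2$, every surjective linear isometry of $\ell_p$ is a signed permutation of coordinates.
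\end{thm}

A representation by signed permutations of $\mathbb N$ is a direct summand of a permutation representation: it is the space of odd functions on $\mathbb N\times\{\pm1\}$. Hence, for countable $G$,
\begin{equation}\label{FJ}
\mathcal F(G)=\begin{cases}J(G)&\text{if $G$ has $(T)$,}\\ J(G)\setminus\{2\}&\text{otherwise.}\end{cases}
\end{equation}

\begin{thm}[Fisher--Margulis, see {\cite[Theorem 1.3]{BFGM}}]\label{FM}
A countable group with property $(T)$ has $F\ell_p$ for all $p$ in some interval $[2,2+\varepsilon)$.
\end{thm}

The following remarks will be used often. If $g$ and $h$ commute, then
\begin{equation}\label{comm}
(g-1)b(h)=(h-1)b(g).
\end{equation}
If $b(h)=0$, then $b(hgh^{-1})=hb(g)$ for all $g$. The non-zero level sets of $v\in\ell_p(Y)$ are finite, so if $v$ is $L$-invariant, then every point of $\supp v$ has a finite $L$-orbit. Finally, if $gv=v$ on $\supp v$, then $gv=v$ everywhere, because the two functions have the same norm.

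\subsection{Medians and inequalities}

Call a function $w$ on a $G$-set \emph{centred} if it tends to $0$ at infinity and each of the sets $\{w\ge0\}$, $\{w\le0\}$ contains at least half of every finite orbit. Subtracting a median on each finite orbit turns any $v\in\ell_q(Y)$ into a centred element of $\ell_q(Y)$ with the same coboundary.

Let $w$ be centred, let $z$ be constant on orbits, and suppose $w-z\in\ell_q(Y)$. Then $z=0$ on infinite orbits, and $|z|\le|w-z|$ on at least half of each finite orbit. So $\|z\|_q^q\le2\|w-z\|_q^q$, and
\begin{equation}\label{med}
\|w\|_q\le C_q\|w-z\|_q .
\end{equation}

The first lemma uses the Mazur map as in \cite{Cz,LO,MS}. The second is the standard extrapolation of Poincar\'e inequalities, compare \cite{Mat,BO}.

\begin{lem}\label{interval}
The set $J(G)$ is an initial interval.
\end{lem}
\begin{proof}
Let $p<q$, $q\in J(G)$, and let $b$ be a cocycle in $\ell_p(Y)$. Then $b=\partial v$ with $v\in\ell_q(Y)$ centred. The function $w=\sgn(v)|v|^{p/q}$ is centred, and $|gw-w|\le2|gv-v|^{p/q}$. So $\partial w$ is a cocycle in $\ell_q(Y)$, and therefore $w-z\in\ell_q(Y)$ for some $z$ constant on orbits. By \eqref{med}, $w\in\ell_q(Y)$, that is, $v\in\ell_p(Y)$.
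\end{proof}

\begin{lem}\label{poincare}
Let $G$ be generated by a finite set $S$, and suppose $J(G)\ne\emptyset$. For every $G$-set $Y$ and every $p>0$ there is $C$ such that $\|v\|_p\le C\max_{s\in S}\|sv-v\|_p$ for all centred $v\in\ell_p(Y)$.
\end{lem}
\begin{proof}
Choose $q\in J(G)$ with $q<p$. The map $\partial$ sends $\ell_q(Y)$ onto the space of cocycles, which is a closed subspace of $\ell_q(Y)^S$. The open mapping theorem, valid also for $q<1$, and \eqref{med} give $\|w\|_q\le C'\max_s\|sw-w\|_q$ for centred $w\in\ell_q(Y)$. Take $w=\sgn(v)|v|^{p/q}$. Then
$$|sw-w|\le \tfrac pq\,|sv-v|\,(|sv|+|v|)^{p/q-1},$$
and H\"older's inequality gives $\|v\|_p^{p/q}\le C\|v\|_p^{p/q-1}\max_s\|sv-v\|_p$.
\end{proof}

\subsection{Steinberg groups}

Let $R$ be an associative unital ring and $n\ge3$. The group $\St_n(R)$ has generators $e_{ij}(r)$, where $1\le i\ne j\le n$ and $r\in R$, and relations
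\begin{gather*}
e_{ij}(r)e_{ij}(r')=e_{ij}(r+r'),\qquad [e_{ij}(r),e_{jl}(r')]=e_{il}(rr')\quad(i\ne l),\\
[e_{ij}(r),e_{lm}(r')]=1\quad(j\ne l,\ i\ne m).
\end{gather*}
It is perfect, and it is generated by the subgroups $U_j=e_{j-1,j}(R)$, with indices modulo $n$.

\begin{thm}[Ershov--Jaikin-Zapirain \cite{EJ}; Krsti\'c--McCool \cite{KM}]\label{St}
If $R$ is finitely generated and $n\ge3$, then $\St_n(R)$ has property $(T)$. If $R$ is finitely presented and $n\ge4$, then $\St_n(R)$ is finitely presented.
\end{thm}

We need a finitely presented ring in which all non-zero integers are invertible. Let $R_0$ have generators $u,u',s,s',h,h'$ and relations
$$u'u=s's=h'h=1,\qquad hu=u,\qquad hs=s(h+1).$$
Then $hs^mu=(m+1)s^mu$, so $1=(m+1)\,u'(s')^mh's^mu$ for all $m\ge0$. The ring $R_0$ acts on any infinite dimensional rational vector space $V$. Indeed, write $V=\bigoplus_{m\ge0}V_m$ with $V_m\cong V$. Let $u$ be an isomorphism onto $V_0$, let $s$ be the shift, let $h=m+1$ on $V_m$, and let $u',s',h'$ be left inverses.

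In the next two lemmas $n\ge5$, and $R$ is a finitely generated ring in which all non-zero integers are invertible. The root subgroups $e_{ij}(R)$ are then divisible. Hence a group generated by root subgroups has no proper subgroup of finite index, and its finite orbits are fixed points.

Much more general fixed point theorems for Steinberg groups are due to Mimura \cite{Mi}. The case we need has a short proof.

\begin{lem}\label{StJ}
$J(\St_n(R))=(0,\infty)$.
\end{lem}
\begin{proof}
By Lemma \ref{interval} it suffices to consider a cocycle $b$ in $\ell_p(Y)$ with $p>1$. Let $K_0$ be generated by the $e_{ij}(R)$ with $i,j\in\{2,3,4\}$. Let $K_1$ and $K_2$ be its conjugates by $e_{12}(1)$ and $e_{25}(1)$. These three groups have $(T)$ and commute with $U=e_{15}(R)$. For $u\in U$ and $s\in K_i$, identity \eqref{comm} gives $\|(s-1)b(u)\|_p\le2\|b(s)\|_p$. By Lemma \ref{poincare} for $K_i$, the restrictions of the vectors $b(u)$ to $Y\setminus Y^{K_i}$ are bounded in $\ell_p$.

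The group $\Gamma=\langle K_0,K_1,K_2\rangle$ is perfect. It contains $e_{13}(r)=[e_{12}(1),e_{23}(r)]$ and $e_{35}(1)=[e_{32}(1),e_{25}(1)]$, so it contains $U$. On $Y^\Gamma=\bigcap_iY^{K_i}$ the cocycle $b|_\Gamma$ is a homomorphism to an abelian group, so it vanishes there. Thus $b$ is bounded on $U$, and by symmetry on every root subgroup.

Each group $\langle U_i,U_j\rangle$ is a product of at most three root subgroups. So it has bounded orbits in the affine action, and it has a fixed point by uniform convexity. Let $v_j$ be a fixed point of $U_j$. The $U_j$-invariant vectors are those supported in $Y^{U_j}$. Hence the fixed points of $U_j$ are exactly the vectors that agree with $v_j$ on $Y\setminus Y^{U_j}$. Any two of these $n$ prescriptions are compatible, so one vector of $\ell_p(Y)$ satisfies them all. It is fixed by $\St_n(R)$.
\end{proof}

The next lemma is a case of the orthogonality results of \cite[Section 4]{EJ}.

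\begin{lem}\label{proj}
In a unitary representation of $\St_n(R)$, let $Q_j$ be the orthogonal projection onto the $U_j$-invariant vectors. Then the $Q_j$ commute, and their product is the projection onto the invariant vectors.
\end{lem}
\begin{proof}
Subgroups $U_j$ with non-adjacent indices commute, so by symmetry we need only consider $U_2=e_{12}(R)$ and $U_3=e_{23}(R)$. They preserve the space of $e_{13}(R)$-invariant vectors and commute on it. In its orthogonal complement, let $v$ be $U_2$-invariant and $w$ be $U_3$-invariant. It suffices to show that $v\perp w$.

Let $m\neq0$ be an integer. Conjugating by $e_{12}(r/m)$ gives
$$\langle e_{23}(m)v,v\rangle=\langle e_{13}(r)e_{23}(m)v,v\rangle\qquad(r\in R).$$
The closed convex hull of each $e_{13}(R)$-orbit in this complement contains $0$, so the inner product vanishes. Thus the vectors $e_{23}(m)v$, $m\in\mathbb Z$, are pairwise orthogonal. They all have the same inner product with $w$, which must therefore be $0$.
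\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mainfp}}

We attach a group to each sequence of integers $1=\nu_0<\nu_1<\cdots$. To obtain property $(T)$ we shall use the condition
\begin{equation}\label{E}
\text{there is $k\ge1$ such that}\quad \nu_{j+k}\ge(4^k+1)\nu_j\quad\text{for all }j\ge0.
\end{equation}
If it holds, fix such a $k$ and put $N=4^k+1$. Otherwise put $N=5$. Let $A$ be the alternating group on $[N]=\{1,\dots,N\}$. It is perfect.

\subsection{Construction of permutations}

Put $D=\mathbb Z\times\{0,1,2,\dots\}$. For $j\ge0$ let $X_j=\{(j,i):0\le i<\nu_j\}$, and let $X=\bigcup_{j\ge0}X_j$. The \emph{position} of $(j,i)\in X$ is $i$. Positions on $D\setminus X$ are given by a fixed bijection with $\mathbb Z$. We use three permutations of $D$.
\begin{itemize}
\item $\phi(j,i)=(j+1,i)$. Thus $\phi X_j\subset X_{j+1}$.
\item $c$ adds $1$ to the position on $D\setminus X$, and adds $1$ modulo $\nu_j$ to the position on each $X_j$.
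\item $d$ fixes $X\setminus\phi X$ pointwise and moves all other points in one infinite cycle.
\end{itemize}
If $(\nu_j)$ is computable, we make these choices computably.

Let $B_0=\{(j,0):j\ge0\}$, and let $B_1$ consist of the point of $D\setminus X$ with position $0$. Let $B_2$ be the set of points of $D$ whose position is non-zero and has even $2$-adic valuation. Let $\mathcal B$ be the Boolean algebra generated by the translates of $B_0,B_1,B_2$ under powers of $c$.

\begin{lem}\label{boole}
The algebra $\mathcal B$ contains all singletons. For each $m\ge1$, the set $D$ is the disjoint union of a finite set $E_m$ and the members of a finite family $\mathcal P_m\subset\mathcal B$ such that $B\cap c^mB=\emptyset$ for $B\in\mathcal P_m$. If $(\nu_j)$ is computable, the sets $E_m$ and Boolean expressions for the singletons and the members of $\mathcal P_m$ can be computed.
\end{lem}
\begin{proof}
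The point $(j,0)$ is the only point of $B_0$ whose first return to $B_0$ under $c$ takes exactly $\nu_j$ steps. So $\{(j,0)\}\in\mathcal B$. Every singleton is a translate of such a set or of $B_1$.

Let $E_m$ be the union of the $X_j$ with $\nu_j\le10m$, and let $x\notin E_m$. The list $x,cx,\dots,c^{10m-1}x$ contains $5m$ successive points with consecutive positions. Among the first $4m$ of these positions there is one, say $i$, whose valuation exceeds that of $m$ by exactly one. Then $i+m$ has the same valuation as $m$. Hence, for some $0\le l<10m$, exactly one of $x$ and $c^mx$ lies in $c^{-l}B_2$. Take for $\mathcal P_m$ the pieces into which these $10m$ sets cut $D\setminus E_m$, allowing empty pieces.
\end{proof}

Let $\phi,c,d$ act on the first coordinate of $D\times[N]$. For $a\in A$ and $B\subset D$, let $a_B$ send $(x,i)$ to $(x,a(i))$ if $x\in B$ and fix it otherwise. Write $a_x=a_{\{x\}}$. Call $c$ and the elements $a_D,a_{B_0},a_{B_1},a_{B_2}$, for $a\in A$, the \emph{basic generators}. We have
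$$ca_Bc^{-1}=a_{cB},\qquad a_{D\setminus B}=a_Da_B^{-1},\qquad [a_B,a'_{B'}]=[a,a']_{B\cap B'}.$$
Since $A$ is perfect, a Boolean expression for $B\in\mathcal B$ yields a word for $a_B$ in the basic generators. Fix such words for the singletons and, separately for each $m$, for the members of $\mathcal P_m$.

Let $\Sigma$ be the abstract group generated by symbols $\phi$, $d$ and the basic generators, subject to the following relations between these words. Here $a,a'\in A$, $x,x'\in D$, $m\ge1$ and $B\in\mathcal P_m$.
\begin{enumerate}
\item[(S1)] The maps $a\mapsto a_x$ and $a\mapsto a_B$ are homomorphisms. We denote their images by $A_x$ and $A_B$.
\item[(S2)] $[a_x,a'_{x'}]=1$ for $x\ne x'$, and $ga_xg^{-1}=a_{gx}$ for $g\in\{\phi,c,d\}$.
\item[(S3)] $[a_B,c^ma'_Bc^{-m}]=1$, and $a_D=\prod_{x\in E_m}a_x\prod_{B\in\mathcal P_m}a_B$.
\end{enumerate}
The permutations above satisfy these relations, so $\Sigma$ acts on $D\times[N]$.

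By Higman's theorem \cite{Hi}, a finitely generated group with a recursively enumerable set of relations embeds in a finitely presented group. So if $(\nu_j)$ is computable, we can choose a finitely presented group $P\supset\Sigma$. Otherwise we put $P=\Sigma$.

\subsection{Construction of the groups}\label{groups}

The induced $P$-set $P\times_\Sigma(D\times[N])$ contains the $\Sigma$-set $D\times[N]$. After adding countably many fixed points, identify the complement of $D\times[N]$ with $D\times\{N+1\}$. Let $V$ be the rational vector space with basis $D$. Then $P$ acts linearly on $V^{N+1}$. Put $n=2N+4$ and $W=V^n$, with basis $D\times[n]$. We extend automorphisms of $V^{N+1}$ to $W$ by the identity.

Every $g\in GL(V^{N+1})$ then becomes a product of elementary $n\times n$ matrices over $\End V$. Indeed, write $V^{N+2}$ as a sum of copies of $V^{N+1}$ indexed by $\mathbb Z$, with the original copy in place $0$. Then $g\oplus1=[h,s]$, where $s$ is the shift and $h$ equals $g$ in the places $\ge0$ and $1$ in the others. By Whitehead's lemma, commutators in $GL_{N+2}$ of any ring become products of elementary matrices in $GL_{2N+4}$.

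We need a few more elements of $GL(V^{N+1})$. Let $\epsilon$ change the signs of the basis vectors in $\phi X\times\{1\}$. If \eqref{E} holds, choose a permutation $\gamma$ of $D\times[N]$ that maps $X_j\times[N]$ into $X_{j+k}\times\{1\}$ for all $j$. In that case let $\epsilon'$ change the signs on $\gamma(X\times[N])$, and let $\epsilon''$ change the signs on $D\times\{1\}$.

Write these elements and the generators of $P$ as products of elementary matrices. Adjoin to $R_0$ one free non-commuting variable for each entry that occurs. This gives a finitely presented ring $R$ acting on $V$, and hence an action of $\St_n(R)$ on $W$. Each of the elements above lifts to $\St_n(R)$. Fix lifts, and keep the names $\epsilon,\epsilon',\epsilon'',\gamma$ for the corresponding ones.

Let $L_i\subset\St_n(R)$ be generated by the $e_{lm}(R)$ with $m\ne i$. It fixes the $i$-th summand of $W$ pointwise. It is generated by an image of $\St_{n-1}(R)$ and one element $e_{im}(1)$, so it is finitely generated. Any two distinct $L_i$ generate $\St_n(R)$.

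\begin{defi}
Take new generators $\tau_1,\dots,\tau_N$, and put
$$\tau=\tau_1\cdots\tau_N,\qquad \zeta=\phi\tau^{-1}\phi^{-1}\tau^2.$$
The group $G_\nu$ is the quotient of the free product of $\St_n(R)$, $P$ and the free group on the $\tau_i$ by the following relations.
\begin{enumerate}
\item[(G1)] Each generator of $P$ equals its lift to $\St_n(R)$.
\item[(G2)] $[\tau_i,\tau_j]=1$, $[\tau_i,L_i]=1$, and $a_D\tau_ia_D^{-1}=\tau_{a(i)}$ for $a\in A$.
\item[(G3)] $\tau$ commutes with the basic generators and with $\phi\tau\phi^{-1}$, and $[\zeta,d]=1$.
\item[(G4)] $\phi\tau_1\phi^{-1}=[\tau_1,\epsilon]$.
\item[(G5)] Only if \eqref{E} holds: $\gamma\tau\gamma^{-1}=[\tau_1^{2^{k-1}},\epsilon']$ and $\epsilon''\tau_1(\epsilon'')^{-1}=\tau_1^{-1}$.
\end{enumerate}
\end{defi}

These amount to finitely many relations. So $G_\nu$ is finitely generated, and by Theorem \ref{St} it is finitely presented if $(\nu_j)$ is computable. Let $K$ be the image of $\St_n(R)$ in $G_\nu$. It contains the image of $P$. Other subgroups keep their names in $G_\nu$.

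The relations come from an affine action on the space of real functions on the countable set $W$. For $x\in X_j$, let $\xi_i$ take the value $2^{-j}$ at the basis vector $(x,i)$ and the value $-2^{-j}$ at its negative. Let $\xi_i$ vanish elsewhere, and put $\xi=\xi_1+\dots+\xi_N$. Let $\St_n(R)$ and $P$ act by permuting $W$, and let $\tau_i$ act as the translation by $\xi_i$.

Then (G1) and (G2) hold. The function $\xi$ is invariant under the basic generators. The function $2\xi-\phi\xi$ is supported on the vectors $\pm(x,i)$ with $x\in X\setminus\phi X$, which $d$ fixes. This gives (G3). Relations (G4) and (G5) follow from
$$\phi\xi_1=\xi_1-\epsilon\xi_1,\qquad \gamma\xi=2^{k-1}(\xi_1-\epsilon'\xi_1),\qquad \epsilon''\xi_1=-\xi_1.$$
We call the resulting action of $G_\nu$ the \emph{model action}. Its cocycle takes values in the module $M=\mathbb Z[K]\xi_1$.

The main results follow from the next three theorems.

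\begin{thm}\label{series}
$J(G_\nu)=\{p>0:\sum_j\nu_j2^{-jp}=\infty\}$.
\end{thm}

\begin{thm}\label{kazhdan}
(a) If \eqref{E} holds, then $G_\nu$ has property $(T)$.

(b) If $q\ge1$ and $\liminf_j2^{-jq}(\nu_0+\dots+\nu_j)=0$, then $G_\nu$ acts by affine isometries on an $L_q$ space without a fixed point.
\end{thm}

\begin{thm}\label{effective}
If $G$ is any finitely presented group, then $J(G)$ is effective.
\end{thm}

We first make the deduction, and then prove the three theorems in turn.

\subsection{Deduction of Theorems \ref{main} and \ref{mainfp} and Corollary \ref{cor}}

The necessity of the conditions in Theorems \ref{main} and \ref{mainfp} follows from \eqref{FJ}, Lemma \ref{interval}, Theorem \ref{FM} and Theorem \ref{effective}. The empty set is the spectrum of $\mathbb Z$. For the other sets we need an elementary lemma.

\begin{lem}\label{limsup}
Let $p_1\ge p_2\ge\cdots$ be real numbers with limit $p_c>0$. Suppose that the set of pairs $(m,r)$ with $r\in\mathbb Q$ and $r<p_m$ is recursively enumerable. Then there is a computable sequence of rationals $(r_l)$ such that $\limsup r_l=p_c$ and $r_l\ge p_c$ infinitely often.
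\end{lem}
\begin{proof}
Enumerate without repetition the pairs $(m,i)$ of positive integers with $(i-1)/m<p_m$, and list the numbers $i/m$. Each $m$ contributes finitely many terms, and the largest of them lies in $[p_m,p_m+1/m)$.
\end{proof}

Let $I$ be a non-empty initial interval. There are rationals $r_1,r_2,\dots$ such that, for $p>0$,
\begin{equation}\label{rl}
\begin{aligned}
p\in I&\ \Longrightarrow\ r_l\ge p\ \text{ for infinitely many }l,\\
p\notin I&\ \Longrightarrow\ r_l\le p-1/l\ \text{ for all large }l.
\end{aligned}
\end{equation}
For $I=(0,p_c)$ with $p_c=\sup q_i$, take $r_l=\max_{i\le l}q_i-1/l$. For $I=(0,p_c]$, take any sequence with upper limit $p_c$ and with $r_l\ge p_c$ infinitely often. If $I$ is effective, then $(r_l)$ can be chosen computable. In the second case this follows from Lemma \ref{limsup} with $p_m=\sup_{i\ge m}q_i$.

Choose rationals $1\le\lambda<\Lambda$ such that $\lambda<2^p$ for all positive $p\notin I$. Define $\nu_0=\omega_0=1$ and, for $j\ge1$,
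$$\nu_j=\lceil\lambda\nu_{j-1}\rceil+\omega_j,\qquad
\omega_j=\begin{cases}\lceil2^{jr_l}\rceil&\text{if }j=j_l\text{ for some }l\ge1,\\ 1&\text{otherwise.}\end{cases}$$
Here $j_0=0$, and $j_l$ is the first index $j>\max(j_{l-1},l^2)$ at which
$$\nu_0+\dots+\nu_{j-1}\le\Lambda^{j-1}/l.$$
Such an index is always reached, because $\nu_j\le\lambda\nu_{j-1}+2$ as long as $\omega_j=1$. The sequence $(\nu_j)$ is strictly increasing, and it is computable if $(r_l)$ is. Moreover,
$$\liminf_j\Lambda^{-j}(\nu_0+\dots+\nu_j)=0,\qquad \omega_j\le\nu_j\le2\sum_{i\le j}\lambda^{j-i}\omega_i .$$

If $p\in I$, then \eqref{rl} shows that infinitely many terms of $\sum_j\nu_j2^{-jp}$ are at least $1$. If $p\notin I$, then $\omega_{j_l}2^{-j_lp}\le2^{-l}+2^{-j_lp}$ for large $l$, and so
$$\sum_j\nu_j2^{-jp}\le\frac{2}{1-\lambda2^{-p}}\sum_i\omega_i2^{-ip}<\infty .$$
By Theorem \ref{series}, $J(G_\nu)=I$.

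Take first $\lambda=1$ and $\Lambda=4$. By Theorem \ref{kazhdan}(b) with $q=2$, the group $G_\nu$ does not have $(T)$, so $\mathcal F(G_\nu)=I\setminus\{2\}$. If $\sup I>2$, we may instead take $\lambda>4$ with $\log_2\lambda\in I$. Then \eqref{E} holds for any $k$ with $\lambda^k\ge4^k+1$, so $\mathcal F(G_\nu)=I$ by Theorem \ref{kazhdan}(a). This proves Theorems \ref{main} and \ref{mainfp}. For Corollary \ref{cor}, take $I=(0,\infty)$ and $4<\lambda<\Lambda\le2^q$. \qed

\subsection{Proof of Theorem \ref{series}}

If the series converges, then $M\subset\ell_p(W)$. The model action preserves $\ell_p(W)$ and has no fixed point, since $\tau_1$ is a non-zero translation. So $p\notin J(G_\nu)$.

Now suppose that the series diverges. Write $G=G_\nu$, and let $b$ be a cocycle in $\ell_p(Y)$. We show that $b$ becomes zero after adding a coboundary.

\medskip\noindent\emph{Step 1: choice of the origin.}
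By (G2) and (G4), the group $G$ is generated by $K$ and $\tau_1K\tau_1^{-1}$. In particular it is perfect, so all $b(g)$ vanish on $Y^G$, and we may assume $Y^G=\emptyset$. Then $Y^K\cap\tau_1Y^K=\emptyset$.

By Lemma \ref{StJ} we may assume $b|_K=0$. Let $v=b(\tau_1)\mathbf 1_{Y^K}$. It is $K$-invariant, and $\tau_1v$ vanishes on $Y^K$. Replacing $b$ by $b+\partial v$, we keep $b|_K=0$ and obtain $b(\tau_1)=0$ on $Y^K$. Since $b(\tau_{a(i)})=a_Db(\tau_i)$, every $b(\tau_i)$ vanishes on $Y^K$.

The vector $b(\tau_i)$ is $L_i$-invariant, so it is supported in $Y^{L_i}\setminus Y^K$. For $i\ne j$ we have $Y^{L_i}\cap Y^{L_j}=Y^K$. So $b(\tau_j)$ vanishes on the $\tau_i$-invariant set $Y^{L_i}$. By \eqref{comm}, $\tau_jb(\tau_i)=b(\tau_i)$ on this set, and hence everywhere. Therefore
$$f:=b(\tau)=b(\tau_1)+\dots+b(\tau_N).$$
The summands have disjoint supports, which the elements $a_D$ permute transitively. Consequently
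\begin{equation}\label{moved}
\text{every point of $\supp f$ is moved by some $a_D$.}
\end{equation}
Also, if $f=0$, then $b$ vanishes on $K$ and on all $\tau_i$. It remains to prove $f=0$.

\medskip\noindent\emph{Step 2: locating the support of $f$.}
For $y\in Y$ and $Z\subset D$ put
$$Z(y)=\{x\in D: A_x\text{ does not fix }y\},\qquad Y_Z=\{y\in Y:Z(y)=Z\}.$$
By (S2), $gY_Z=Y_{gZ}$ for $g\in\{\phi,c,d\}$. We claim that $Z(y)$ is a non-empty finite subset of $X$ whenever $y\in\supp f$. The argument is the classical one showing that $A\wr\mathbb Z$ is not residually finite.

Let $H\subset K$ be generated by the basic generators. By (G3), $f$ is $H$-invariant, so the orbit $Hy$ is finite. Choose $m\ge1$ such that $c^m$ acts trivially on it. By (S3), each $A_B$ with $B\in\mathcal P_m$ acts on $Hy$ through an abelian quotient, hence trivially. By (S2), the same holds for $A_x$ whenever $c^mx\ne x$. So $Z(y)$ lies in the set of fixed points of $c^m$, which is a finite subset of $X$. If $Z(y)$ were empty, the product formula in (S3) would show that every $a_D$ fixes $y$, contrary to \eqref{moved}. This proves the claim.

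For a non-empty finite set $Z\subset X$ put $\mu(Z)=\|f\mathbf 1_{Y_Z}\|_p$. Then
\begin{equation}\label{mu}
\sum_Z\mu(Z)^p=\|f\|_p^p<\infty,\qquad \mu(cZ)=\mu(Z).
\end{equation}

\medskip\noindent\emph{Step 3: $\mu(\phi Z)=\mu(Z)/2$.}
The vector $b(\zeta)$ is $d$-invariant by (G3). If $Z'\subset\phi X$ is non-empty and finite, then the sets $d^mZ'$ are pairwise distinct. So $b(\zeta)$ has the same norm on the infinitely many disjoint sets $Y_{d^mZ'}$, and
\begin{equation}\label{zeta}
b(\zeta)=0\quad\text{on }Y_{Z'} .
\end{equation}

Put $\sigma_l=\phi^{-l}\tau\phi^l$ and $\zeta_l=\phi^{-l}\zeta\phi^l=\sigma_{l-1}^{-1}\sigma_l^2$. By (G3) and (S2), $\sigma_l$ commutes with $\sigma_{l-1}$ and with every $A_x$. In particular it preserves each $Y_Z$. Fix a non-empty finite $Z\subset X$. Then $\beta(g)=b(g)\mathbf 1_{Y_Z}$ is a cocycle on the group generated by the $\sigma_l$. For $l\ge0$ put
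$$f_l=\beta(\sigma_l)=\phi^{-l}\big(f\mathbf 1_{Y_{\phi^lZ}}\big).$$
By \eqref{mu}, $\|f_l\|_p=\mu(\phi^lZ)\to0$.

For $l\ge1$, equation \eqref{zeta} with $Z'=\phi^lZ$ gives $\beta(\zeta_l)=0$. Since $\sigma_l^{2m}=\sigma_{l-1}^m\zeta_l^m$, we get $\beta(\sigma_l^{2m})=\beta(\sigma_{l-1}^m)$. By induction, $\beta(\sigma_l^{2^lm})=\beta(\tau^m)$. The cases $m=1$ and $m=2$ give
\begin{equation}\label{roots}
f_0=\beta(\sigma_l^{2^l}),\qquad \tau f_0=\sigma_l^{2^l}f_0 .
\end{equation}
By \eqref{comm}, $(\sigma_l-1)f_0=(\sigma_l^{2^l}-1)f_l$, and this tends to $0$ uniformly.

Let $y\in\supp f_0$. The number $f_0(y)$ is isolated among the values of $f_0$. So for large $l$ the finite level set of $f_0$ through $y$ is $\sigma_l$-invariant, and \eqref{roots} gives $(\tau f_0)(y)=f_0(y)$. Hence $\tau f_0=f_0$. The same conclusion for $\phi Z$ in place of $Z$ says that $\sigma_1f_1=f_1$. Thus $f_0=\beta(\sigma_1^2)=2f_1$, which proves $\mu(\phi Z)=\mu(Z)/2$.

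\medskip\noindent\emph{Step 4: counting.}
Suppose $\mu(Z)>0$, and let $j$ be the largest index such that $Z$ meets $X_j$. The corresponding index for $\phi^lZ$ is $j+l$. The $c$-translates of $\phi^lZ$ cover $X_{j+l}$, so there are at least $\nu_{j+l}/\#Z$ of them. Different values of $l$ give different sets. By \eqref{mu} and Step 3,
$$\|f\|_p^p\ \ge\ \frac{\mu(Z)^p}{\#Z}\sum_{l\ge0}\nu_{j+l}2^{-lp}=\infty,$$
a contradiction. So all $\mu(Z)$ vanish, and $f=0$. \qed

\subsection{Proof of Theorem \ref{kazhdan}}

(a) Consider a unitary representation of $G_\nu$ without non-zero invariant vectors. Let $Q$ be the projection onto the $K$-invariant vectors, and let $Q_j$ be as in Lemma \ref{proj}. By (G2), the contraction $\Theta=Q\tau_iQ$ does not depend on $i$. By (G5) it is self-adjoint.

For $j\ne i$ we have $U_j\subset L_i$, so $\tau_i$ commutes with $Q_j$. Hence, for $i<N$,
$$Q\tau_i\tau_{i+1}\cdots\tau_NQ=Q\tau_i\Big(\prod_{j\ne i}Q_j\Big)Q_i\,\tau_{i+1}\cdots\tau_NQ=\Theta\,Q\tau_{i+1}\cdots\tau_NQ .$$
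It follows that $Q\tau Q=\Theta^N$.

For a $K$-invariant vector $w$, relation (G5) and the triangle inequality give $\|\tau w-w\|\le2^k\|\tau_1w-w\|$. Squaring, we obtain
$$1-\Theta^N\le4^k(1-\Theta)$$
on the range of $Q$. So every $t$ in the spectrum of $\Theta$ on this range satisfies $1-t^N\le4^k(1-t)$. Since $N>4^k$, this inequality fails on some interval $(1-\eta,1)$. Moreover, $1$ is not an eigenvalue, since an eigenvector would be fixed by $K$ and $\tau_1$. Thus $\Theta\le1-\eta$, and
$$\|\tau_1w-w\|^2\ge2\eta\|w\|^2\quad\text{for all $K$-invariant }w.$$
As $K$ has $(T)$, a sequence of almost invariant unit vectors $v_m$ would satisfy $\|v_m-Qv_m\|\to0$, contradicting this inequality. So $G_\nu$ has $(T)$.

(b) We use a truncation in the spirit of Dixmier's singular traces. Let $\xi^{(j)}$ be obtained from $\xi_1$ by replacing the values of modulus less than $2^{-j}$ by $0$. Then $\|\xi^{(j)}\|_q\ge1$. Choose a free ultrafilter along which $2^{-jq}(\nu_0+\dots+\nu_j)\to0$.

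Suppose that $\theta\in\mathbb Z[K]$ and $\theta\xi_1=0$. The function $\theta\xi^{(j)}=\theta(\xi^{(j)}-\xi_1)$ is bounded by $C_\theta2^{-j}$, and its support has at most $C_\theta(\nu_0+\dots+\nu_j)$ points. So $\|\theta\xi^{(j)}\|_q\to0$ along the ultrafilter. Therefore
$$\theta\xi_1\longmapsto\big(\theta\xi^{(j)}/\|\xi^{(j)}\|_q\big)_j$$
is a well-defined $K$-equivariant homomorphism from $M$ to the ultrapower of $\ell_q(W)$. This ultrapower is an $L_q$ space, and the closed sublattice generated by the image of $M$ is an invariant separable $L_q$ space. Composing the cocycle of the model action with this homomorphism gives an affine isometric action in which $\tau_1$ is the translation by a unit vector. \qed

\subsection{Proof of Theorem \ref{effective}}

Fix a finite presentation of $G$ with generating set $S$. The intervals $\emptyset$ and $(0,\infty)$ are effective, so assume $J(G)\neq\emptyset$ and $p_c=\sup J(G)<\infty$. Choose rationals $0<\alpha<p_c<\alpha'$.

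For a cocycle $b$ in $\ell_p(Y)$ put $\mathcal E_p(b)=\sum_{s\in S}\|b(s)\|_p^p$. Call $b$ \emph{minimal} if $\mathcal E_p(b+\partial v)\ge\mathcal E_p(b)$ for all finitely supported $v$ with rational values. By density the inequality then holds for all $v\in\ell_p(Y)$. So a non-zero minimal cocycle is not a coboundary.

Conversely, suppose that $b$ is not a coboundary. Choose centred $v_i\in\ell_p(Y)$ such that $\mathcal E_p(b+\partial v_i)$ tends to the infimum of $\mathcal E_p$ on the class of $b$. By Lemma \ref{poincare}, the $v_i$ are bounded in $\ell_p(Y)$. So a subsequence converges pointwise to some $v\in\ell_p(Y)$. By Fatou's lemma, $b+\partial v$ attains the infimum. It is thus minimal, and it is non-zero. Minimality is preserved by scaling and by restriction to an orbit.

We conclude that $p\notin J(G)$ if and only if there are a transitive $G$-set $Y$, a point $y_0\in Y$ and a minimal cocycle $b$ in $\ell_p(Y)$ with
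$$\max_{s\in S}\|b(s)\|_\infty=\max_{s\in S}|b(s)(y_0)|=1 .$$

Let $\mathbb F$ be the free group on $S$. We encode such data by $p$, the stabiliser $U\subset\mathbb F$ of $y_0$, and the numbers $u_{s,g}=b(s)(gy_0)$. This gives a point of the compact space
$$\Omega=[\alpha,\alpha']\times\{0,1\}^{\mathbb F}\times[-1,1]^{S\times\mathbb F}$$
whenever $p\in[\alpha,\alpha']$. For an integer $m\ge1$, a point of $\Omega$ encodes such data with $\mathcal E_p(b)\le m$ exactly when the following conditions hold.
\begin{enumerate}
\item $U$ is a subgroup containing all conjugates of the relators, and $u_{s,g}=u_{s,gh}$ for $h\in U$.
\item $b(\rho)(gy_0)=0$ for each relator $\rho$ and each $g\in\mathbb F$. After expansion by the cocycle identity, this is a linear equation in finitely many coordinates $u_{s,g'}$.
\item $\max_s|u_{s,1}|=1$.
\item $\sum_{s}\sum_{i\le l}|u_{s,g_i}|^p\le m$ whenever $g_1,\dots,g_l$ lie in distinct cosets of $U$.
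\item $\mathcal E_p(b+\partial v)-\mathcal E_p(b)\ge0$ for each finite rational combination $v$ of point masses at points $g_iy_0$. The difference is read as a finite sum over the distinct points among the $g_iy_0$ and $sg_iy_0$.
\end{enumerate}
Each instance of these conditions has the form $h\le0$, where $h$ is an explicit computable continuous function of finitely many coordinates of $\Omega$. The instances can be listed computably, uniformly in $m$.

Let $p_m$ be the least first coordinate of a solution, and put $p_m=\alpha'$ if there is none. By the characterisation above, $(p_m)$ is non-increasing with limit $p_c$. If $p_c\notin J(G)$, then $p_m=p_c$ for some $m$.

Let $r\in[\alpha,\alpha')$ be rational. Then $r<p_m$ if and only if there is no solution with $p\le r$. By compactness, this happens if and only if some finite set of instances $h_1,\dots,h_l$ satisfies
$$\min_{\Omega\cap\{p\le r\}}\ \max_{i\le l}h_i>0 .$$
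This minimum involves finitely many coordinates and can be computed to any precision. So the set of pairs $(m,r)$ with $r\in\mathbb Q$ and $r<p_m$ is recursively enumerable.

If $J(G)=(0,p_c)$, then $p_c=p_m$ for some $m$, and so $p_c$ is the supremum of a computable sequence of rationals. If $J(G)=(0,p_c]$, then $p_c$ is the upper limit of such a sequence by Lemma \ref{limsup}. In both cases $J(G)$ is effective. \qed

\end{document}
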